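\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\KK{{\mathbb K}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\bE{{\mathbf E}}
\def\bP{{\mathbf P}}
\def\p{\partial}
\def\ep{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\newtheorem{defi}[prop]{Definition}

\begin{document}

\title{K\"ahler-Einstein metrics on smooth Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
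We prove that every smooth Fano hypersurface of degree at least $13$ is K-stable, and so carries a K\"ahler-Einstein metric. The same holds for every degree $d\geq 3$ in dimensions $n<2d-2$.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

A Fano variety is a projective variety $X$ with klt singularities whose anticanonical divisor is ample. A K\"ahler metric $\omega$ on a smooth Fano variety is K\"ahler-Einstein if $Ric(\omega)=\omega$. Such a metric exists exactly when $X$ is K-polystable. This is due to Chen, Donaldson and Sun \cite{CDS} and Tian \cite{T2}, and it also holds for singular $X$, see \cite{LXZ}. We use K-stability in the form given by Fujita \cite{Fu1} and Li \cite{Li}.

\begin{defi}
Let $(X,B)$ be a klt pair with $-K_X-B$ ample. For a prime divisor $E$ over $X$, let $A_{X,B}(E)$ be its log discrepancy and put
$$S_{X,B}(E):=\int_0^\infty\frac{{\rm vol}(-K_X-B-sE)}{{\rm vol}(-K_X-B)}\,ds .$$
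The pair is K-semistable if $A_{X,B}(E)\geq S_{X,B}(E)$ for all $E$, and K-stable if the inequality is always strict.
\end{defi}

For toric varieties the existence problem is completely understood. By Wang and Zhu \cite{WZ} for manifolds, and Shi and Zhu \cite{SZ} for orbifolds, a K\"ahler-Ricci soliton always exists, and it is Einstein when the Futaki invariant vanishes. Without symmetry the problem is much harder, and its basic test case is that of hypersurfaces. A smooth hypersurface $X\subset\PP^{n+1}$ of degree $d$ is Fano when $d\leq n+1$, and its index is then $n+2-d$. It is a well known conjecture that all of these are K-stable for $d\geq3$, see the survey \cite{Xu}. We prove it for all but ten degrees, in every dimension.

\begin{theo}\label{thm:main}
Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $d$, with $3\leq d\leq n+1$. Suppose that
$$d\geq 13\qquad\text{or}\qquad 2d>n+2 .$$
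Then $X$ is K-stable. In particular it admits a K\"ahler-Einstein metric.
\end{theo}

\begin{rem}
We do not prove the whole conjecture. The degrees $3\leq d\leq12$ in dimensions $n\geq 2d-2$ are not covered by Theorem \ref{thm:main}. Some of these cases are settled in Example \ref{ex:low}.
\end{rem}

Tian \cite{T1} treated cubic surfaces. The Fermat hypersurfaces are K-stable, see \cite{Zh}, and hence so is a general hypersurface of each degree. For arbitrary smooth hypersurfaces, Fujita \cite{Fu2} proved the conjecture in index one and Abban and Zhuang \cite{AZ1} in index two. The strongest general result we know is that of Abban and Zhuang \cite{AZ2}, who allow index at most $n^{1/3}$, that is, $d\geq n+2-n^{1/3}$. Cubic threefolds and fourfolds are due to Liu and Xu \cite{LX} and Liu \cite{Liu}. Spotti and Sun \cite{SS} reduced the case of all cubics to the ordinary double point volume gap, which is the subject of the recent preprint \cite{OAI}. We do not use that result.

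As in \cite{OSS,SS,LX}, we approach $X$ by K-stable hypersurfaces and study the K-polystable limit $X_0$. Those papers identify $X_0$ from its singularities, which we do not try to do. Instead we extend the degeneration to the ambient space, in the smallest possible way. If $X_0\neq X$, the constant vector fields $\p/\p x_a$ survive in the limit, and we use their flows to destabilize $X_0$. Passing from $X$ to a pair $(\PP^{n+1},cX)$ is familiar from wall crossing \cite{ADL}. Moving a valuation by a generic translation goes back to Berkovich \cite{Be}.

The paper is arranged as follows. In section \ref{section:val} we estimate how a valuation changes under the flow of a derivation. In section \ref{section:deg} we construct the ambient degeneration. In section \ref{section:existence} we prove Theorem \ref{thm:main}, and we close with two examples.

\section{Valuations and derivations on a graded ring}\label{section:val}

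In this section $G=\bigoplus_{m\geq0}G_m$ is a finitely generated normal Gorenstein graded domain over $\CC$, with the Hilbert function of a polynomial ring:
$$\dim G_m=\binom{m+N-1}{N-1}.$$
Put $Y=\Spec G$. There is a nowhere vanishing $N$-form $\Omega$ on $Y_{reg}$, homogeneous of degree $N$.

By a \emph{valuation} on $G$ we mean $w=a\ord_E$, where $a\geq 0$ is rational and $E$ is a prime divisor on some birational model of $Y$. We require $w$ to be graded, that is, $w(\sum f_m)=\min w(f_m)$ for $f_m\in G_m$. Negative values are allowed. Set $A(w):=a(1+\ord_E\Omega)$. A logarithmic form has at most a simple pole along $E$, so
\begin{equation}\label{eqn:A}
A(w)=\max\ w\Big(\frac{\Omega}{d\log f_1\wedge\dots\wedge d\log f_N}\Big),
\end{equation}
where $f_1,\dots,f_N$ run over algebraically independent rational functions (compare \cite{Te}).

Choose in each $G_m$ a basis adapted to the filtration defined by $w$. For $h>0$, give each basis vector of degree $m$ the probability $(1-e^{-h})^Ne^{-hm}$. We write $\bP_h$ and $\bE_h$ for this probability and its expectation. The law of $w$ does not depend on the bases. Define
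$$\sigma(w):=\lim_{h\to0}\bE_h[hw],\qquad Z_h(\theta,w):=\bE_h[e^{-\theta hw}].$$
The limit exists. Indeed $|w|\leq C\deg$, the average of $w/m$ over the basis of $G_m$ converges \cite{BJ}, and $\sigma(w)$ is $N$ times its limit. On a basis which is not adapted, the values of $w$ can only be smaller.

\begin{lem}\label{lem:regular}
Let $\ell_1,\dots,\ell_b\in G_1$ be a regular sequence. If $w\geq0$ and $w(\ell_i)\geq1$ for all $i$, then $\sigma(w)\geq b$ and $\limsup_{h\to0}Z_h(\theta,w)\leq(1+\theta)^{-b}$ for $\theta>0$.
\end{lem}

\begin{proof}
The ring $G$ is free over $\CC[\ell_1,\dots,\ell_b]$, so it has a homogeneous basis $\{\ell^\beta f_j\}$. We have $w(\ell^\beta f_j)\geq|\beta|$. Under $\bP_h$ the $h\beta_i$ are independent, and they tend to exponential variables of mean one.
\end{proof}

A nonzero derivation $D$ of negative degree is locally nilpotent. Its \emph{order} with respect to $w$ is the minimum of $w(Df)-w(f)$ over nonzero homogeneous $f\in G$. The minimum exists because $w$ is divisorial or trivial.

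\begin{lem}\label{lem:flow}
Let $D$ be a derivation of degree $-p<0$ and of order $o$. For $\eta\in\QQ$ put
$$w'(f):=\min_{j\geq0}\{w(D^jf)-j\eta\},\qquad \Delta:=\max\{\eta-o,0\}.$$
Then $w'$ is a valuation, and
$$A(w')\leq A(w)-\Delta,\qquad \sigma(w')\geq\sigma(w)-\Delta/p .$$
If moreover $p=1$, $\eta>0$, $w\geq-\eta\deg$ and $0<\theta<1/\eta$, then $w'\geq-\eta\deg$ and
$$\log Z_h(\theta,w')\leq\log Z_h(\theta,w)+\frac{\theta\Delta}{1-\theta\eta}.$$
\end{lem}

\begin{proof}
If $\eta\leq o$ then $w'=w$, so assume $\eta>o$. The automorphism $\Phi=\exp(\tau D)$ of $G[\tau]$ preserves $\Omega\wedge d\tau$. This is because its Jacobian is a unit, hence constant, and equals $1$ at $\tau=0$. Extend $w$ by $W(\sum f_j\tau^j)=\min\{w(f_j)-j\eta\}$, and let $W'=W\circ\Phi$. With respect to $\Omega\wedge d\tau$ we have $A(W')=A(W)=A(w)-\eta$. The restriction of $W'$ to $\CC(Y)$ is $w'$, which is therefore divisorial or trivial. It is clearly graded.

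Choose $f_1,\dots,f_N$ realizing (\ref{eqn:A}) for $w'$, and $f$ with $w(Df/f)=o$. The function $H=\Phi^{-1}(f)$ satisfies $\p_\tau H=-\Phi^{-1}(Df)$, so $W'(\p_\tau H/H)=o$. Applying (\ref{eqn:A}) to $W'$ and $f_1,\dots,f_N,H$ gives $A(w)-\eta\geq A(w')-o$. This is the first inequality.

For $s\in[o,\eta]$ let $w^s(f)=\min_j\{w(D^jf)-js\}$, so that $w^o=w$ and $w^\eta=w'$. For irrational $s$, each value of $w^s$ can be written uniquely as $a-js$ with $a\in\QQ$ and $j\in\ZZ_{\geq 0}$. Let $n(m,a,j)$ be its multiplicity on an adapted basis of $G_m$. For fixed $m$ these multiplicities are constant outside finitely many $s$. Thus the values on an adapted basis are continuous and piecewise affine in $s$, with slope $-j$.

We have $w^s(Df)\geq w^s(f)+s$, with equality when $w^s(f)=a-js$ and $j\geq1$. So $D$ is injective on the corresponding graded piece, and
$$n(m+p,a,j+1)\leq n(m,a,j).$$
Now weight the basis vectors in proportion to $e^{-h(m+\theta w^s)}$, where either $\theta=0$ or we are in the last case of the lemma. In that case $w^s\geq-\eta\deg$, so all sums converge. The probability of $j+1$ is at most $e^{-h(p-\theta s)}$ times that of $j$. Hence the mean of $hj$ is at most $1/(p-\theta s)$. For almost every $s$ this gives
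$$\frac{d}{ds}\bE_h[hw^s]\geq-\frac1p,\qquad \frac{d}{ds}\log Z_h(\theta,w^s)\leq\frac{\theta}{1-\theta\eta},$$
in the two cases respectively. It remains to integrate in $s$.
\end{proof}

Let $D_1,\dots,D_\rho$ be commuting nonzero derivations of degree $-1$. Applying Lemma \ref{lem:flow} to them one after another, we get the valuation
\begin{equation}\label{eqn:thick}
w_\eta(f):=\min_\alpha\{w(D^\alpha f)-\eta|\alpha|\}.
\end{equation}
It satisfies the conclusions of the lemma with $p=1$, and with $\Delta$ the sum of the $\rho$ numbers which occur. For $w$ trivial and $\eta=1$ it is $-\deg_D$, where $\deg_Df:=\max\{|\alpha|:D^\alpha f\neq0\}$. Put
$$\gamma:=\rho+\sigma(-\deg_D).$$
For partial derivatives on a polynomial ring, $\gamma=0$. The next lemma says that when $\gamma$ is small, the $D_i$ cannot have large order unless $w$ is widely spread. Let
$$\Lambda(x):=\log\frac{\sinh x}{x},\qquad\lambda:=\sqrt{2\pi(\rho-1)} .$$
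The function $\Lambda$ is convex and increasing for $x\geq 0$. The product formula for $\sinh$ shows that $\Lambda(x)\geq x^2/6-x^4/180$.

\begin{lem}\label{lem:spread}
Suppose $\rho\geq2$ and $\gamma\leq1$.

{\rm (i)} There is an index $i$ such that for every $w\geq0$, the order $o$ of $D_i$ satisfies $o\,(e^{1-\gamma/\rho}-1)\leq\sigma(w)$.

{\rm (ii)} Suppose that all $D_i$ have order at least $\eta>0$, and that $w\geq-\eta\deg$. Then for $0<\theta<1/\eta$,
$$\liminf_{h\to0}\log Z_h(\theta,w)+\theta\sigma(w)\geq\Lambda\Big(\frac{\theta\eta(\lambda-2)}2\Big).$$
\end{lem}

\begin{proof}
Order multi-indices by degree, and then lexicographically. Fix an ordered basis of each graded piece of $\bigcap\ker D_i$. For homogeneous $f\neq0$, let $\alpha$ be the largest multi-index with $D^\alpha f\neq0$. Then $D^\alpha f$ is killed by all $D_i$, and we let $u$ be the largest basis vector occurring in it. The labels $(\alpha,u)$ define a complete flag in each $G_m$, with $m=|\alpha|+\deg u$. So we may regard $\bP_h$ as a measure on the set $\Gamma$ of labels. Since $|\alpha|=\deg_Df$, we have $\bE_h[h|\alpha|]\to\rho-\gamma$. If $\alpha_i\geq1$, then $D_if$ has the label $(\alpha-e_i,u)$.

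(i) Choose $i$ with $\limsup\bE_h[h\alpha_i]\geq1-\gamma/\rho$. We may assume $o>0$. Take one vector for each label of degree $m$ with $\alpha_i\geq j$. Then $D_i^j$ maps these to independent vectors of $G_{m-j}$ on which $w\geq oj$. Hence $\bP_h(w\geq oj)\geq e^{hj}\bP_h(\alpha_i\geq j)$. Summing over $j\geq 1$,
$$\bE_h[hw]\geq o\,\bE_h\Big[h\sum_{j=1}^{\alpha_i}e^{hj}\Big]\geq o\,\bE_h[e^{h\alpha_i}-1].$$
Now apply Jensen's inequality.

(ii) Let $\xi(\alpha,u)$ be the largest value of $w$ on vectors with label $(\alpha,u)$. These numbers are the values of $w$ on a basis adapted to both $w$ and the flag. When $\alpha_i\geq1$ we have
\begin{equation}\label{eqn:shift}
(\alpha-e_i,u)\in\Gamma,\qquad\xi(\alpha-e_i,u)\geq\xi(\alpha,u)+\eta .
\end{equation}
Consider the pairs $(a,u)$ with $a\in\RR_{\geq 0}^\rho$ and $(\lfloor a/h\rfloor,u)\in\Gamma$. Give them the probability density proportional to $e^{-r-h\deg u}$, where $r=\sum a_i$. Then $(\alpha,u)=(\lfloor a/h\rfloor,u)$ has law $\bP_h$, and $0\leq r-h|\alpha|\leq h\rho$.

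Condition on $u$ and $a/r$. By (\ref{eqn:shift}), $r$ then has the Gamma density $r^{\rho-1}e^{-r}/(\rho-1)!$ restricted to an interval starting at $0$, and renormalized. Let $P\in(0,1]$ be the Gamma measure of that interval, and let $Q$ be the Gamma quantile function. We may write $r=Q(Pq)$ with $q$ uniform on $[0,1]$. By Stirling's inequality the Gamma density is at most $1/\lambda$, so $Q'\geq\lambda$.

This has two consequences. First, the conditional mean $\bar r$ satisfies
$$\rho-\bar r=\int_0^1\big(Q(q)-Q(Pq)\big)\,dq\geq\frac{\lambda(1-P)}2 .$$
Taking expectations, $\bE_h[\lambda P]\geq\lambda-2\gamma-o(1)\geq\lambda-2-o(1)$. Second, $\xi+\eta|\alpha|$ is nonincreasing in $q$ by (\ref{eqn:shift}), and therefore
$$-h\xi=\eta\lambda Pq+\psi(q)+O(h),$$
where $\psi$ is nondecreasing and the error is at most $\eta\rho h$. Two nondecreasing functions of $q$ are positively correlated. Together with Jensen's inequality this gives
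$$\log\int_0^1e^{-\theta h\xi}\,dq+\theta\int_0^1h\xi\,dq\geq\log\int_0^1e^{\theta\eta\lambda P(q-1/2)}\,dq-O(h).$$
The last logarithm is $\Lambda(\theta\eta\lambda P/2)$. Finally take expectations, using the concavity of $\log$ on the left and the convexity of $\Lambda$ on the right.
\end{proof}

\section{Degenerations of a smooth hypersurface}\label{section:deg}

From now on $N=n+2$, and $X=\{F=0\}\subset\PP^{N-1}$ is smooth of degree $3\leq d\leq N-1$. We assume that \emph{$X$ is not K-stable}. The automorphism group of $X$ is finite \cite{MM}, so $X$ is not K-polystable either. Set
$$\ep:=\frac{d-1}{N-1},\qquad c:=\frac{N\ep}{d}=1-\frac{1-\ep}{d}.$$

A general member of the pencil through $X$ and the Fermat hypersurface is K-stable, by \cite{Zh} and the openness of K-stability \cite{BLX,LXZ}. By the properness of K-moduli \cite{LXZ}, we obtain the following after a finite base change:
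\begin{itemize}
\item a discrete valuation ring $\cO$, with uniformizer $t$, residue field $\CC$ and fraction field $\KK$;
\item a form $F_t\in\cO[x_1,\dots,x_N]$ of degree $d$ with $F_t\equiv F$ modulo $t$;
\item a $\QQ$-Gorenstein family $\mathcal X$ over $\cO$, whose generic fibre is $\{F_t=0\}$ and whose special fibre $X_0$ is a K-polystable Fano variety.
\end{itemize}
In particular $X_0\not\cong X$.

Let $\mathcal L$ be the closure in $\mathcal X$ of a hyperplane section. Since $(N-d)\mathcal L\sim-K_{\mathcal X}$, it is an ample $\QQ$-Cartier Weil divisor. Let $L_0$ be its restriction to $X_0$, and put
$$\cR:=\bigoplus_{m\geq 0} H^0(\mathcal X,m\mathcal L)\subset\KK[x]/(F_t).$$
The sheaves $\cO_{\mathcal X}(m\mathcal L)$ are Cohen-Macaulay \cite[Corollary 5.25]{KM}. With Kawamata-Viehweg vanishing this gives
$$\cR/t\cR=R_0:=\bigoplus_{m\geq 0} H^0(X_0,mL_0).$$
As $-K_{X_0}\sim(N-d)L_0$, the cone $\Spec R_0$ is klt and Gorenstein.

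For $f\in\KK[x]$ let $v(f)$ be the largest $j$ such that the class of $f$ lies in $t^j\cR$. Since $R_0$ is a domain, $v$ is a semivaluation, with $v(F_t)=\infty$. Adding a multiple of $X_0$ to $\mathcal L$, we may assume $\min_iv(x_i)=0$. For real $s\geq0$ define
$$v_s(f):=\min_\alpha\{v(\p^\alpha f)+s|\alpha|\}.$$
This is a Gauss valuation of the polynomial $f(x+q)$ in new variables $q$. So it is multiplicative, and finite for $f\neq0$. The classes of the $x_i$ in the domain $R_0$ are not all zero, and $X$ is smooth. Hence $\min_av(\p_aF_t)=0$, and
$$v_s(F_t)=s.$$
Call $s$ \emph{admissible} if the ring $\{v_s\geq0\}$ maps onto $\cR$.

\begin{lem}\label{lem:k}
There is a smallest admissible number $k$. It is rational and positive.
\end{lem}

\begin{proof}
Take homogeneous generators $r_i$ of $\cR$. Let $\phi_i(s)$ be the maximum of $v_s$ over the homogeneous lifts of $r_i$. Then $s$ is admissible if and only if all $\phi_i(s)\geq0$. This holds for large $s$.

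Fix a lift $f$ of $r_i$, of degree $m$, and a basis $f_1,\dots,f_l$ of $F_t\KK[x]_{m-d}$. With the induced valuations on exterior powers,
$$\phi_i(s)=v_s(f\wedge f_1\wedge\dots\wedge f_l)-v_s(f_1\wedge\dots\wedge f_l).$$
The map $f\mapsto(\p^\alpha f)_\alpha$ embeds $\KK[x]_m$ in a space with a basis adapted to all $v_s$. So both terms are minima of finitely many affine functions of $s$ with integer coefficients. Thus $k$ exists and is rational.

On homogeneous polynomials $v_0$ is the least order in $t$ of a coefficient. So if $k=0$, then $\cR=\cO[x]/(F_t)$ and $X_0=X$, which is false.
\end{proof}

The formula for $\phi_i$ is compatible with adjoining a root of $t$, so we may assume $k\in\ZZ$. Put
$$\cS:=\{v_k\geq0\}\subset\KK[x],\qquad G:=\cS/t\cS .$$
Let $z\in G_d$ and $\bar x_i\in G_1$ be the classes of $t^{-k}F_t$ and $x_i$. The operators $t^k\p_a$ preserve $\cS$. They induce commuting derivations $\delta_1,\dots,\delta_N$ of $G$, of degree $-1$.

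\begin{prop}\label{prop:G}
The ring $G$ is as in section \ref{section:val}, and $Y=\Spec G$ is klt. Moreover:

{\rm (a)} $G/zG=R_0$, and some $\bar x_i$ is nonzero in $R_0$.

{\rm (b)} $\delta_a\bar x_i=0$ and $\delta_az=g_a$, where $g_a:=(\p_aF)(\bar x)$. The $g_a$ have the same zero set in $Y$ as the ideal $I:=(\bar x_1,\dots,\bar x_N)$.

{\rm (c)} The ring $\bigcap_a\ker\delta_a$ does not map onto $R_0$.

{\rm (d)} Every valuation $w$ on $G$ satisfies
\begin{equation}\label{eqn:stable}
A(w)-c\,w(z)\geq(1-\ep)\,\sigma(w).
\end{equation}
\end{prop}

\begin{proof}
Each $\cS_m$ is a lattice in $\KK[x]_m$, and $v_k$ is multiplicative. So $G$ is a domain with the required Hilbert function. The kernel of the surjection $\cS\to\cR$ is $t^{-k}F_t\,\cS$, which gives (a). It follows that $G$ is finitely generated, normal and Gorenstein. It is klt by inversion of adjunction. Part (b) holds because $k>0$ and $X$ is smooth.

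Suppose (c) fails. Choose homogeneous $f_i\in\cS$ whose classes are killed by all $\delta_a$ and map to generators of $R_0$. By Nakayama's lemma they map to generators of $\cR$. From $v_k(t^k\p_af_i)>0$ we get $v(\p^\alpha f_i)+k|\alpha|>0$ for all $\alpha\neq0$. So $v_s(f_i)\geq0$ for $s$ slightly less than $k$. This contradicts the choice of $k$.

For (d), let $P_0=\Proj G$. The group $\CC^*$ acts freely on $\Spec R_0$ outside codimension two, and hence also on $Y$. So $G$ is the section ring of an ample $\QQ$-Cartier Weil divisor $L$ on $P_0$, with $-K_{P_0}\sim NL$ and $X_0=\{z=0\}\sim dL$. The $z$-adic filtration degenerates $G$ to $R_0[z]$. Thus it degenerates $(P_0,X_0)$ to the projective cone over $(X_0,dL_0)$, together with its divisor at infinity.

We use the following fact \cite[Proposition 2.11]{LZ}. Let $V$ be a K-semistable Fano variety of dimension $n$, with $-K_V\sim_\QQ rM$ and $0<r\leq n+1$. Then the projective cone over $(V,M)$ is K-semistable when its divisor at infinity is given the coefficient $1-\frac r{n+1}$. Here $r=(N-d)/d$, so this coefficient is $c$. By the openness of K-semistability \cite{BLX}, the pair $(P_0,cX_0)$ is K-semistable.

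Now $-K_{P_0}-cX_0\sim_\QQ(1-\ep)NL$. So K-semistability is exactly (\ref{eqn:stable}) for valuations $w$ given by the order of vanishing of sections along a divisor over $P_0$. Any valuation on $G$ is a nonnegative multiple of one of these, plus a multiple of $\deg$. Adding $\deg$ increases both sides of (\ref{eqn:stable}) by $N-cd=(1-\ep)N$.
\end{proof}

\section{Existence of K\"ahler-Einstein metrics}\label{section:existence}

We keep the assumption that $X$ is not K-stable. Two integers govern the argument:
$$\rho:=\text{the rank of }\delta_1,\dots,\delta_N\text{ over }\CC(Y),\qquad b:=\text{the height of }I .$$
Both are positive by Proposition \ref{prop:G}. Let $D_1,\dots,D_\rho$ be independent derivations among the $\delta_a$. Define $\gamma$ as in section \ref{section:val}, and put $\kappa:=\ep/(1-\ep)$.

\begin{lem}\label{lem:pure}
We have $\gamma\geq0$ and $\gamma+\kappa(\rho-1)\leq1-1/d$. In particular $\rho\leq N/d$.
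\end{lem}

\begin{proof}
Apply (\ref{eqn:thick}) to the trivial valuation with $\eta=1$. At the $i$-th step $D_i$ has order $0$. Indeed, it commutes with $D_1,\dots,D_{i-1}$, and by independence it does not vanish on their common kernel. Hence $\Delta=\rho$. So $w=-\deg_D$ satisfies $A(w)\leq-\rho$ and $\gamma\geq0$. Also $w(z)\geq-1$ by Proposition \ref{prop:G}(b). Then (\ref{eqn:stable}) gives
$$\ep\rho+(1-\ep)\gamma\leq c,$$
which is the stated inequality. Finally $c/\ep=N/d$.
\end{proof}

\begin{prop}\label{prop:one}
We have $\rho\geq2$.
\end{prop}

\begin{proof}
Suppose $\rho=1$. Then $\delta_a=g_aD'$ for a rational derivation $D'$ of degree $-d$ with $D'z=1$. If $D'$ preserves $G$, then it is locally nilpotent and $G=(\ker D')[z]$. This contradicts Proposition \ref{prop:G}(c).

So there are a homogeneous $f\in G$ and a $\CC^*$-invariant prime divisor $E\subset Y$ such that $D'f$ has a pole along $E$. All $g_a$ vanish on $E$, and hence so does $I$. Let $w=\ord_E$, and let $\ell$ be a nonzero $\bar x_i$. Then $A(w)=1$, and $\sigma(w)\geq w(\ell)\geq1$ as in Lemma \ref{lem:regular}.

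Fix $a$ with $g_a\neq0$. Apply Lemma \ref{lem:flow} to $D=\delta_a$ with $\eta=w(g_a)\geq d-1$. Since $w(Df)<\eta$, we have $\Delta\geq1$. Also $w'(z)\geq0$, because $Dz=g_a$ and $D^2z=0$. So (\ref{eqn:stable}) gives
\begin{equation}\label{eqn:one}
1-\Delta\geq(1-\ep)\sigma(w')\geq(1-\ep)(\sigma(w)-\Delta).
\end{equation}
That is, $\ep(1-\Delta)\geq(1-\ep)(\sigma(w)-1)$. This forces $\Delta=1$ and $\sigma(w)=1$. In particular $w(\ell)=1$, and $D$ has order $\eta-1\geq d-2\geq1$.

We claim that ${\rm div}(\ell)=E$. Otherwise ${\rm div}(\ell)$ has another component $E'$. Choose a homogeneous $\varphi\in G$ which vanishes on $E$ but not on $E'$. The image of $\varphi^jG$ in $(G/\ell G)_m$ has dimension at least that of $\CC[E']_{m-j\deg\varphi}$. For $j\leq m/(2\deg\varphi)$ this is a fixed positive fraction of $\dim (G/\ell G)_m$. Hence in the basis $\{\ell^if_l\}$ of Lemma \ref{lem:regular} we can choose the $f_l$ so that $hw(f_l)$ has mean bounded away from zero. This gives $\sigma(w)>1$, and the claim follows.

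By the claim and the normality of $G$, we have $DG\subset\ell G$. So $D/\ell$ is a derivation of $G$ of degree $-2$. Since $D\ell=0$, Lemma \ref{lem:flow} for $D/\ell$ and $\eta-1$ produces the same $w'$ and $\Delta$. Therefore $\sigma(w')\geq1/2$, contradicting the first inequality of (\ref{eqn:one}).
\end{proof}

The next step uses the theorem of Druel, Guenancia and P\u aun \cite[Theorem A]{DGP}: the tangent sheaf of a K\"ahler-Einstein Fano variety is slope polystable with respect to $-K$. It applies to $X_0$, which is K\"ahler-Einstein by \cite{LXZ}.

\begin{prop}\label{prop:b}
We have $b\leq\rho$.
\end{prop}

\begin{proof}
Suppose $b\geq\rho+1$. The $\delta_a$ span a saturated subsheaf of $T_Y$ of rank $\rho$. Let $\cT$ be the reflexive sheaf on $P_0$ of its sections of degree zero. Let $\cT'\subset\cT$ be the reflexive subsheaf of fields which kill $z$. It has rank $\rho-1\geq1$. For $q\in\CC^N$, the derivation $\delta_q=\sum q_a\delta_a$ is a section of $\cT(-L)$, and $\delta_qz=g_q:=\sum q_ag_a$.

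Let $B\subset P_0$ be the zero set of $I$. It is the base locus of the $g_q$, and it has codimension at least $\rho+1$. Let $B'$ be the set where $P_0$ is singular or $\cT$ does not give a subbundle of $T_Y$. It has codimension at least two. Outside $B\cup B'$, the map $dz:\cT\to\cO_{P_0}(dL)$ is surjective with kernel $\cT'$.

For general $q_1,\dots,q_{\rho-1}$ consider
$$V:=\{g_{q_1}=\dots=g_{q_{\rho-1}}=0\}\subset P_0 .$$
It has pure codimension $\rho-1$, and it meets $B\cup B'$ in a subset of codimension at least two in $V$. On the rest of $V$, the $\delta_{q_i}$ are sections of $\cT'(-L)$. They are independent at the general point of every component of $V$. To see this, note that the tuples $(y,q_1,\dots,q_{\rho-1})$ with $y\notin B\cup B'$ and all $g_{q_i}(y)=0$ form a vector bundle over $P_0\setminus(B\cup B')$. This is irreducible, and independence holds on a dense open subset of it.

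Cut $V$ by general members of a very ample multiple of $L$. We get a complete curve which avoids $B\cup B'$ and has class proportional to $L^{N-2}$. The section $\delta_{q_1}\wedge\dots\wedge\delta_{q_{\rho-1}}$ is nonzero on each of its components. Hence
\begin{equation}\label{eqn:slope}
c_1(\cT')\cdot L^{N-2}\geq(\rho-1)L^{N-1}.
\end{equation}

Now let $C$ be a general complete intersection curve in $X_0$. The variety $P_0$ is smooth along the smooth locus of $X_0$, and a reflexive sheaf on a smooth variety is locally free outside codimension three. So $\cT'$ is locally free near $C$. The class of $C$ is also proportional to $L^{N-2}$, so by (\ref{eqn:slope}) the slope of $\cT'|_C$ is at least $L\cdot C$.

Sections of $\cT'$ kill $z$, so they define a map $\cT'|_{X_0}\to T_{X_0}$. This map is generically injective. Indeed $\cT'$ gives a subbundle of $T_Y$ at the generic point of the divisor $\{z=0\}$. It does not contain the Euler field there, because it kills some $\bar x_i$ which is nonzero in $R_0$. Thus $T_{X_0}$ has a subsheaf of slope at least $L\cdot C$. But its own slope is $\frac{N-d}{N-2}\,L\cdot C$, which is smaller since $d\geq3$. This contradicts \cite{DGP}.
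\end{proof}

\begin{prop}\label{prop:last}
We have
\begin{equation}\label{eqn:small}
d-1\leq\frac{\rho}{1-e^{1/\rho-1}},
\end{equation}
and $d\leq12$.
\end{prop}

\begin{proof}
The log canonical threshold of $I$ on $Y$ is at most its height $b$ \cite[Theorem 18.22]{Ko}. Take a divisor which computes it on an equivariant log resolution, and rescale. We get a valuation $w\geq0$ with $w(I)=1$ and $A(w)\leq b$. Since $G$ is Cohen-Macaulay, $b$ general linear combinations of the $\bar x_i$ form a regular sequence. So Lemma \ref{lem:regular} applies to $w$.

Put $\eta=d-1$ and form $w'=w_\eta$ as in (\ref{eqn:thick}), starting with the derivation $D_i$ of Lemma \ref{lem:spread}(i). If $o$ is the order of that derivation, then $\Delta\geq\eta-o$. Since $w(g_a)\geq\eta$, we have $w'(z)\geq0$. So (\ref{eqn:stable}) and Lemma \ref{lem:flow} give
\begin{equation}\label{eqn:squeeze}
b-\Delta\leq\sigma(w)-\Delta\leq\sigma(w')\leq(1+\kappa)(b-\Delta).
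\end{equation}
In particular $0\leq\Delta\leq b\leq\rho$.

Let $\phi=e^{1-\gamma/\rho}-1$. By Lemma \ref{lem:pure} we have $\phi\geq1-\gamma\geq\kappa$. From Lemma \ref{lem:spread}(i) and (\ref{eqn:squeeze}),
$$\eta\leq\Delta+o\leq\Delta+\frac{b+\kappa(b-\Delta)}{\phi}\leq b\Big(1+\frac1\phi\Big).$$
As $b\leq\rho$ and $\gamma\leq1$, this proves (\ref{eqn:small}).

Suppose now that $d\geq13$, so that $\eta\geq12$. For $\rho=2,3,4,5,6$, the right side of (\ref{eqn:small}) is less than $5.1$, $6.2$, $7.6$, $9.1$, $10.7$ respectively. Hence $\rho\geq7$.

Take $\theta=1/(\rho\eta)$. Then $1/(1-\theta\eta)=1+\frac1{\rho-1}$, and $\kappa\leq\frac1{\rho-1}$ by Lemma \ref{lem:pure}. Lemmas \ref{lem:regular} and \ref{lem:flow}, together with (\ref{eqn:squeeze}), give
\begin{align*}
\limsup_{h\to 0}\log Z_h(\theta,w')+\theta\sigma(w')
&\leq-b\log(1+\theta)+\frac{\theta\Delta}{1-\theta\eta}+\theta(1+\kappa)(b-\Delta)\\
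&\leq\frac{b\theta^2}2+\frac{b\theta}{\rho-1}.
\end{align*}
On the other hand, every $D_i$ has order at least $\eta$ with respect to $w'$. So Lemma \ref{lem:spread}(ii) bounds the left side from below by $\Lambda(x)$, where $x=(\lambda-2)/(2\rho)$. Using $b\leq\rho$, we conclude that
$$\rho\Lambda(x)\leq\frac1{2\eta^2}+\frac{\rho}{\eta(\rho-1)}\leq\frac1{288}+\frac7{72}<0.1007 .$$

The quantity $(\lambda-2)/\sqrt\rho$ increases with $\rho$. So $(\lambda-2)^2/\rho\geq(\sqrt{12\pi}-2)^2/7>2.448$. Also $x^2\leq\pi/(2\rho)<0.225$. Therefore
$$\rho\Lambda(x)\geq\frac{(\lambda-2)^2}{24\rho}\Big(1-\frac{x^2}{30}\Big)>0.1012,$$
a contradiction.
\end{proof}

We have shown that if $X$ is not K-stable, then $2\leq\rho\leq(n+2)/d$ and $d\leq12$. This proves Theorem \ref{thm:main}, the metric being provided by \cite{CDS,T2}.

\begin{ex}
The mechanism is already visible at an Eckardt point. Let $F=x_1^{d-1}x_2+x_2^d+f(x_3,\dots,x_N)$, with $f$ a smooth form of degree $d$. Rescale the variables with the weights $(0,d,1,\dots,1)$. In the limit $G$ is a polynomial ring, $z=x_1^{d-1}x_2+f$, and the only surviving derivation is $\p_2$. The proof of Proposition \ref{prop:one} takes $w=\ord_{x_1}$, and produces the monomial valuation $w'$ with weights $(1,1-d,0,\dots,0)$. Here $w'(z)=0$ and $A(w')=\sigma(w')=2-d$. So (\ref{eqn:stable}) fails exactly when $d\geq3$.
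\end{ex}

\begin{ex}\label{ex:low}
Theorem \ref{thm:main} covers, for instance, all smooth quartics of dimension $3\leq n\leq5$ and all smooth quintics of dimension $4\leq n\leq7$. In degrees $7$ to $12$ the proof gives more than we stated. For $d=7,8,9,10,11,12$, the inequality (\ref{eqn:small}) forces $\rho\geq3,4,5,5,6,7$ respectively. Since $\rho\leq(n+2)/d$, every smooth Fano hypersurface of these degrees is K-stable when
$$n\leq18,\ 29,\ 42,\ 47,\ 63,\ 81$$
respectively.
\end{ex}

\end{document}
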